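\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\ind}[1]{\mathbb{I}\{#1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bF}{\mathbf{F}}

\title{Optimality of Spectral Clustering\\ among Algorithms with Subquadratic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points from a balanced mixture of $k$ isotropic Gaussians in dimension $p\asymp n$, spectral clustering beats random guessing once the centers are more than $(4k^2p/n)^{1/4}$ apart. For large $k$, exhaustive search succeeds at much smaller distances, and it has been conjectured that no efficient method does. We prove that the spectral threshold, with its exact constant, is the threshold for all multi-pass algorithms with limited memory. Below it, an algorithm that reads the data $T$ times and stores $S$ bits cannot beat random guessing if $TS=o(n^2)$. The algorithm may perform arbitrary computations, and no complexity-theoretic assumption is used. Above it, power iteration succeeds with $TS=O(n\log^3n)$.
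\end{abstract}

\section{Introduction}

Spectral clustering groups data points by means of a few leading singular vectors of the data matrix. It is popular because it is cheap. The singular vectors can be found by scanning the data a small number of times while storing only a few vectors. It is natural to ask how much statistical accuracy is given up for this economy.

The isotropic Gaussian Mixture Model is the standard setting for this question. Consider $n$ points in $\R^p$ that form $k$ clusters of equal size, with centers at distance at least $\Delta$ from each other. L\"offler, Zhang and Zhou \cite{LZZ} proved that spectral clustering attains the minimax misclustering rate $\exp(-(1+o(1))\Delta^2/8)$ when $k$ is fixed, $p=O(n)$ and $\Delta\to\infty$. Related optimality results appear in \cite{AFW,Ndaoud,ZZ}. At strong signal, then, nothing is given up.

At weaker signal the picture changes. Let $n/p\to\alpha\in(0,\infty)$. By the phase transition of Baik, Ben Arous and P\'ech\'e \cite{BBP,BGN}, the leading singular vectors are informative for every configuration of centers when $\Delta$ exceeds
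\begin{equation}\label{eq:threshold}
\Delta_*=\Big(\frac{4k^2}{\alpha}\Big)^{1/4},
\end{equation}
and for equidistant centers they are not informative below it. Exhaustive search needs only $\Delta^2\gtrsim\log k+\sqrt{k\log k/\alpha}$ \cite{Banks,EGV}, which for large $k$ is far smaller than $\Delta_*^2$. Lesieur et al.\ \cite{Lesieur} predicted that no efficient algorithm works in between. This would make spectral clustering optimal in a computational sense exactly where it fails to be optimal in the statistical sense.

The evidence for this prediction comes mainly from two restricted families of algorithms. The first consists of approximate message passing and general first order methods, whose limits are known for a number of iterations that does not grow with $n$ \cite{CMW}. The second consists of low-degree polynomials \cite{EGV,CV,MW}. Both families constrain the form of the computation. In this paper we constrain only its resources, and we prove the prediction with the exact constant.

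\begin{theorem}[Informal Statement of the Main Result]\label{thm:informal}
Let $k$ be fixed and $n/p\to\alpha\in(0,\infty)$. Consider algorithms that make $T$ passes over the data and use $S$ bits of memory.
\begin{itemize}
\item If $\Delta>\Delta_*$, spectral clustering beats random guessing with $T=O(\log n)$ and $S=O(n\log^2n)$.
\item If $\Delta<\Delta_*$, no algorithm with $TS=o(n^2)$ beats random guessing.
\end{itemize}
\end{theorem}

The second statement is the contribution of this paper. It covers Lloyd's algorithm, EM, Hartigan's method, systematic-scan Gibbs samplers, message passing, low-rank solvers for semidefinite programs and any combination of these. Such methods may run for $n^{1-c}$ passes if they store $n\,\mathrm{polylog}(n)$ bits. The statement also covers algorithms that spend exponential time on what they have stored. The bound $n^2$ is the size of the data, and for large $k$ it cannot be improved by more than a logarithmic factor (Section \ref{sec:gap}).

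Memory and communication lower bounds are known for parity learning \cite{Raz}, for mean estimation \cite{BGMNW} and for detecting correlations \cite{DS}. The closest work is that of Dudeja and Hsu \cite{DH}, who obtain trade-offs between passes, memory and sample size for tensor PCA and related problems. These results identify orders of magnitude. Simchowitz, El Alaoui and Recht \cite{SER} show that about $\log n$ matrix--vector products are needed to find a spike above the spectral threshold. To our knowledge, no earlier result locates a memory barrier exactly at a spectral phase transition.

The proof combines ideas from communication complexity and from spin glasses. Our decomposition of large sets is a Gaussian version of the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW}, with subspaces in place of coordinates. Our landscape function is a simplified form of the Thouless--Anderson--Palmer free energy \cite{TAP}. Gaussian comparison was applied to that free energy in \cite{CFM,Celentano}. We also use Gaussian conditioning on adaptive queries, as in \cite{Bolthausen,CMW,SER}. The new step is to show that the log-likelihood carried by a short transcript must avoid an interval of values, and that it moves too slowly to jump over this interval.

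\paragraph{Organization} Section \ref{sec:main} introduces the model and the algorithms and states the results. Section \ref{sec:disc} discusses their sharpness and limits. Section \ref{sec:proof} gives three key lemmas, a proof sketch and the proof of the lower bound. The lemmas and the guarantee for spectral clustering are proved in the appendices.

\paragraph{Notation} We write $|A|$, $\|A\|$ and $|A|_*$ for the Frobenius, operator and nuclear norms of a matrix, and $\ip{A}{H}=\mathrm{tr}(A^TH)$. For vectors, $|\cdot|$ is the Euclidean norm. The orthogonal projection onto a subspace $W$ is $P_W$, and $P_W^\perp=I-P_W$. The standard Gaussian measure on any space of matrices is $\gamma$, with expectation $\E_\gamma$. Finally, $[k]=\{1,\dots,k\}$.

\section{Main Results}\label{sec:main}

\subsection{Gaussian Mixture Model}

We observe the matrix $X\in\R^{p\times n}$ with columns
\begin{equation}\label{eq:gmm}
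X_i=\theta^*_{z_i^*}+\epsilon_i,\qquad \epsilon_i\overset{iid}{\sim}\mathcal N(0,I_p),
\end{equation}
where $\theta_1^*,\dots,\theta_k^*\in\R^p$ and $z^*\in[k]^n$ are unknown. Throughout, $k\ge2$ is fixed and $n/p\to\alpha\in(0,\infty)$. The misclustering error is
\[
\ell(z,z^*)=\min_{\phi}\frac1n\sum_{i=1}^n\ind{\phi(z_i)\ne z_i^*},
\]
where $\phi$ ranges over the permutations of $[k]$. Averaging over $\phi$ shows that $\ell\le1-1/k$ for every $z$. This is the error of random guessing.

Let $\mathcal P(\Delta)$ be the set of parameters with $|\theta_a^*-\theta_{a'}^*|\ge\Delta$ for all $a\ne a'$, with $|\theta^*_a|\le n$ for all $a$, and with all cluster sizes within $n^{2/3}$ of $n/k$. The bound on $|\theta_a^*|$ serves only to keep the number of digits under control.

\subsection{Algorithms with Limited Memory}

A \emph{$(T,S)$-algorithm} reads $X_1,\dots,X_n$ in this order, $T$ times over, and keeps a state in $\{0,1\}^S$. After each read, the new state is an arbitrary Borel function of the old state, the column just read, the current time and a random seed. The seed is independent of the data and is not charged to the memory. During the last pass the algorithm emits a label $\hat z_i\in[k]$ when it reads $X_i$, again as an arbitrary Borel function of these quantities. It may depend on $n,p,k$ and $\Delta$.

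\subsection{Spectral Clustering}

To beat random guessing it is enough to use one singular vector and two of the labels. The following version of spectral clustering has two tuning constants, $C_0$ and $L$.

\medskip
\noindent\textbf{Algorithm 1} (Spectral clustering by power iteration).
\begin{enumerate}
\item Compute the sample mean $\bar X$. Let $X_c$ be the matrix with columns $X_i-\bar X$.
\item Draw a uniform unit vector $u\in\R^p$. Repeat $\lceil C_0\log n\rceil$ times: replace $u$ by $X_cX_c^Tu/|X_cX_c^Tu|$.
\item Let $v=X_c^Tu/|X_c^Tu|$, and let $t_i$ be $\sqrt n\,v_i$ truncated to $[-L,L]$. Independently for each $i$, set $\hat z_i=1$ with probability $(1+t_i/L)/2$, and $\hat z_i=2$ otherwise.
\end{enumerate}

The next proposition is a standard consequence of \cite{BGN}. We prove it in Appendix \ref{app:spectral}.

\begin{proposition}\label{prop:spectral}
Let $\Delta>\Delta_*$. For suitable $C_0$ and $L$, Algorithm 1 can be run as a $(T,S)$-algorithm with $T=O(\log n)$ and $S=O(n\log^2n)$, and
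\[
\limsup_{n\to\infty}\ \sup_{\mathcal P(\Delta)}\E\,\ell(\hat z,z^*)<1-\frac1k .
\]
\end{proposition}

\subsection{Optimality}

Our main result says that no algorithm with subquadratic resources has a lower threshold.

\begin{theorem}\label{thm:main}
Let $\Delta<\Delta_*$. For every $\xi>0$ there is $\varepsilon>0$ such that every sequence of $(T,S)$-algorithms with $TS\le\varepsilon n^2$ satisfies
\[
\liminf_{n\to\infty}\ \sup_{\mathcal P(\Delta)}\E\,\ell(\hat z,z^*)\ge1-\frac1k-\xi .
\]
In particular, if $TS=o(n^2)$, the worst-case risk converges to that of random guessing.
\end{theorem}

\subsection{Distributed Protocols}

Theorem \ref{thm:main} follows from a stronger statement, which concerns random centers, allows unequal weights and restricts only communication.

Fix positive weights $w_1,\dots,w_k$ summing to one, and vectors $x_1,\dots,x_k\in\R^r$ with
\begin{equation}\label{eq:isotropic}
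\sum_aw_ax_a=0,\qquad\sum_aw_ax_ax_a^T=I_r .
\end{equation}
Let the labels $z_i^*$ be i.i.d.\ with law $w$, and let $Z\in\R^{n\times r}$ have rows $x_{z_i^*}$. Let $U\in\R^{p\times r}$ and $E\in\R^{p\times n}$ have i.i.d.\ standard Gaussian entries, with $Z,U,E$ independent. For a fixed $\rho>0$, set
\begin{equation}\label{eq:bayes}
X=M+E,\qquad M=sUZ^T,\qquad s=\sqrt{\rho/p}.
\end{equation}
This is model \eqref{eq:gmm} with centers $\theta_a^*=sUx_a$. Its spectral threshold is $\lambda=1$, where
\[
\lambda=\alpha\rho^2 .
\]

Split the columns of $X$ into $B$ consecutive blocks $X^1,\dots,X^B$ of sizes $n_b\in\{\lfloor n/B\rfloor,\lceil n/B\rceil\}$. In a \emph{$B$-player protocol}, player $b$ sees only $X^b$, and the players write bits on a common blackboard. The content of the blackboard determines who writes next. The bit written is an arbitrary Borel function of the writer's block and the blackboard. The output $\hat z\in[k]^n$ is a function of the final blackboard. Shared randomness is allowed.

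\begin{theorem}\label{thm:comm}
Consider model \eqref{eq:bayes} with $\lambda<1$. For every $\xi>0$ there are $B$ and $\varepsilon>0$ such that, uniformly over $B$-player protocols that write at most $\varepsilon n^2$ bits,
\[
\Pb\Big(\ell(\hat z,z^*)\le1-\max_aw_a-\xi\Big)\to0 .
\]
\end{theorem}

The constant labeling has error $1-\max_aw_a+o(1)$, so the protocol does no better than ignoring the data. Each player holds a constant fraction of the sample, and the number of rounds is unrestricted.

\section{Discussion}\label{sec:disc}

\subsection{Quadratic Memory Suffices}\label{sec:gap}

Round every entry of $X$ to a multiple of $n^{-3}$ and then spread it uniformly over its rounding interval. This changes the law of $X$ by $O(1/n)$ in total variation. So two passes and $O(n^2\log n)$ bits reproduce the performance of any estimator.

Exact $k$-means recovers most labels once $\Delta^2\ge C(\log k+\sqrt{k\log k/\alpha})$ for a universal constant $C$ \cite{EGV}; see \cite{Banks} for random centers. For large $k$ this is well below $\Delta_*^2=2k/\sqrt\alpha$. Between the two values, clustering is possible with $TS=O(n^2\log n)$ and impossible with $TS=o(n^2)$. At $\Delta_*$ the resources needed drop to $O(n\log^3n)$.

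\subsection{Other Models of Computation}

Theorem \ref{thm:main} is not a lower bound for all polynomial-time algorithms. It says that a polynomial-time algorithm below $\Delta_*$, if there is one, must have $TS$ of order at least $n^2$.

The reduction to a protocol uses that the data are read in the same order in each pass. We do not cover random access to the columns, or reshuffling between passes. Algorithms that use exact matrix--vector products with $X$ are treated separately in Lemma \ref{lem:query}.

\subsection{Growing $k$ and the Error above the Threshold}

We keep $k$ fixed and do not track how $\varepsilon$ depends on $k$ or on the distance to the threshold. We also do not determine the smallest error attainable with $TS=o(n^2)$ above the threshold. A natural guess is the error of approximate message passing with a spectral start. Proving this would require a version of Lemma \ref{lem:tap} around a nonzero fixed point.

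\section{Proof of Main Results}\label{sec:proof}

Throughout this section and Appendix \ref{app:lemmas} we work in model \eqref{eq:bayes} with $\lambda<1$. We put
\[
\rho'=s^2n,\qquad R=\max_a|x_a|\ge1 .
\]
Thus $s^2p=\rho$ and $\rho\rho'\to\lambda$. We write $Z_b$ and $M^b=sUZ_b^T$ for the parts of $Z$ and $M$ that belong to block $b$. The letter $C$ denotes constants that depend only on $\alpha$, $\rho$ and $(w_a,x_a)_{a\in[k]}$. All statements are for large $n$.

\subsection{Frames and Likelihood Ratios}

A \emph{frame} for $\R^{p\times m}$ is a pair $F=(W,V)$ of subspaces $W\subset\R^p$ and $V\subset\R^m$, each spanned by vectors with rational entries. There are countably many frames. We put $\dim F=\dim W+\dim V$ and order frames by inclusion of both subspaces. The map
\[
\Pi_FY=Y-P_W^\perp YP_V^\perp
\]
is an orthogonal projection on $\R^{p\times m}$. Knowing $\Pi_FY$ is the same as knowing $Y^Tu$ for all $u\in W$ and $Yv$ for all $v\in V$. For $A\in\R^{p\times r}$ and $H\in\R^{m\times r}$ we have the orthogonal decomposition
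\begin{equation}\label{eq:split}
\Pi_F(AH^T)=(P_WA)H^T+(P_W^\perp A)(P_VH)^T,
\end{equation}
and consequently
\begin{equation}\label{eq:nuclear}
|\Pi_F(AH^T)|_*\le|P_WA|\,|H|+|A|\,|P_VH| .
\end{equation}

A \emph{system} $\bF=(F_1,\dots,F_B)$ has one frame for each block, and $\Pi_\bF$ acts block by block. Given $(U,Z)$, the density of $\Pi_\bF X$ with respect to its law under $\gamma$ is $e^{\cL(\bF)}$, where
\begin{equation}\label{eq:loglik}
\cL(\bF)=\ip{\Pi_\bF X}{M}-\tfrac12|\Pi_\bF M|^2 .
\end{equation}

\subsection{Key Lemmas}

The first lemma splits a set that is not too small into cells. Once a frame of moderate dimension is revealed, the density of a cell in any few further directions is bounded.

\begin{lemma}\label{lem:cells}
Let $K>1$, let $h,D\ge1$ be integers, and let $A\subset\R^{p\times m}$ be a Borel set with $\gamma(A)\ge K^{-D}$. Then $A$ has a countable partition into Borel sets $\cC$, each equipped with a frame $F_\cC$ and a bounded function $g_\cC\ge0$ of $\Pi_{F_\cC}Y$, such that:
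\begin{enumerate}
\item $\dim F_\cC\le hD$;
\item $\sum_\cC\E_\gamma g_\cC\le(D+1)\gamma(A)$;
\item $\gamma(\cC\mid\Pi_FY)\le Kg_\cC$ almost surely, for every frame $F\supset F_\cC$ with $\dim F\le\dim F_\cC+h$.
\end{enumerate}
\end{lemma}

The second lemma concerns procedures that see $X$ only through \emph{left queries} $u\mapsto X^Tu$ and \emph{right queries} $v\mapsto Xv$. Each query may depend in an arbitrary measurable way on the earlier answers.

\begin{lemma}\label{lem:query}
For every $\delta>0$ there is $c_1>0$ with the following property. If a procedure makes at most $c_1n$ queries, and $W$ and $V$ are the spans of its left and right query vectors, then
\[
\Pb\big(|P_WU|^2>\delta p\ \text{ or }\ |P_VZ|^2>\delta n\big)\le e^{-c_1n}.
\]
\end{lemma}

The third lemma is a property of the noise alone. For $v\in\R^r$ let
\[
\mathcal I(v)=\sup_{y\in\R^r}\Big\{\ip{y}{v}-\log\sum_aw_ae^{\ip{y}{x_a}}\Big\}.
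\]
For $A\in\R^{p\times r}$ and $H\in[-R,R]^{n\times r}$ with rows $H_i$, define
\begin{equation}\label{eq:Psi}
\Psi(A,H)=s\ip{E}{AH^T}-\frac{1+\rho'}{2}|A|^2-\frac\rho2|H|^2+\frac32s^2|A|^2|H|^2-\sum_{i=1}^n\mathcal I(H_i).
\end{equation}

\begin{lemma}\label{lem:tap}
There are $\delta,c_0>0$, depending only on $\alpha$, $\rho$ and $(w_a,x_a)_{a\in[k]}$, such that with probability $1-o(1)$,
\[
\Psi(A,H)\le-c_0\big(|A|^2+|H|^2\big)+n^{3/4}
\]
for all $A$ with $|A|^2\le4\delta p$ and all $H\in[-R,R]^{n\times r}$.
\end{lemma}

\subsection{Proof Sketch for Theorem \ref{thm:comm}}

\paragraph{Step 1} After $t$ bits, the inputs consistent with the blackboard form a product of $B$ sets, which are typically not too small. Lemma \ref{lem:cells} attaches a low-dimensional system of frames to the input. Up to a small exponential factor, the blackboard says no more about $M$ than these frames do. So it suffices to show that their log-likelihood $\cL_t$ stays below $\iota n$ for a small $\iota$. The difficulty is that the frames are selected by players who see whole blocks. They cannot be treated as queries.

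\paragraph{Step 2} One bit changes the frame of one player, and a single block contributes at most $Cn/\sqrt B$ to $\cL_t$. For large $B$, the sequence $\cL_t$ therefore cannot jump over $(\iota n,2\iota n]$. We show that it is exponentially unlikely to land there.

\paragraph{Step 3} Suppose that it does land there. We enlarge the frames by repeatedly adding the posterior means of $U$ and $Z$, until the frames nearly contain these means. The new directions are genuine queries. We start with at most $2\iota n$ units of information, so Lemma \ref{lem:query} keeps the posterior means small.

\paragraph{Step 4} For frames that contain the posterior means $(\bar U,\bar Z)$, an entropy inequality shows that $\Psi(\bar U,\bar Z)$ is on average almost nonnegative. Lemma \ref{lem:tap} holds uniformly in its arguments, so it does not matter how the frames were selected. It forces $\bar U$ and $\bar Z$ to be negligible. Then $\cL_t$ is negligible too, which is a contradiction.

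\subsection{Proof of Theorem \ref{thm:comm}}

We choose the constants in the following order.
\begin{enumerate}
\item Take $\delta$ and $c_0$ from Lemma \ref{lem:tap}, and $c_1$ from Lemma \ref{lem:query} for this $\delta$.
\item Put $\iota=\min\{c_1/4,\xi^2\}$.
\item Take $B$ large in terms of $\iota$.
\item Take an integer $J$ large in terms of $B$ and $\iota$. In particular, $(B+3)/J\le\iota/2$.
\item Take $\varepsilon$ small in terms of all of these.
\end{enumerate}
The constants $C$ do not depend on $\iota$, $B$, $J$ or $\varepsilon$. We set
\[
N=\lfloor\varepsilon n^2\rfloor,\quad K=e^{n/J},\quad h=(2J+1)r,\quad D=\lceil2\varepsilon Jn\rceil,\quad d=h(D+1).
\]
The ratio $d/n$ can be made arbitrarily small through the choice of $\varepsilon$. All bounds below are uniform over deterministic protocols. So we may fix the shared randomness and assume that exactly $N$ bits are written.

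\subsubsection{Decomposing the Inputs}

The inputs that produce a given blackboard $\sigma$ of length $t$ form a product set $A_\sigma=\prod_bA_{\sigma,b}$. Writing one more bit changes only the factor of the writer. Call $\sigma$ \emph{large} if $\gamma(A_\sigma)\ge K^{-D}$. Prefixes of a large blackboard are large.

Under $\gamma$, the final blackboard fails to be large with probability at most $2^NK^{-D}\le e^{-\varepsilon n^2}$. Given $(U,Z)$, the likelihood ratio of $X$ with respect to $\gamma$ has second moment $e^{|M|^2}$, and $|M|^2\le Cn$ with probability $1-o(1)$. By the Cauchy--Schwarz inequality, the final blackboard is large with probability $1-o(1)$ under $\Pb$ as well.

For a large $\sigma$, apply Lemma \ref{lem:cells} to each factor $A_{\sigma,b}$. We choose the partition as a function of $b$ and the set alone. The whole space is left as one cell, with the zero frame and weight $1$. The products $\cC=\prod_b\cC_b$, labeled by $\sigma$, are the \emph{cells of time $t$}. Each has a system $\bF_\cC$ and a weight $g_\cC=\prod_bg_{\cC_b}$, which is a function of $\Pi_{\bF_\cC}X$. The sets $A_\sigma$ of a given length are disjoint, so
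\begin{equation}\label{eq:mass}
\sum_{\cC\text{ of time }t}\E_\gamma g_\cC\le(D+1)^B\le K .
\end{equation}

Let $\bF\supset\bF_\cC$ be a system that adds at most $2Jr$ dimensions in each block. We claim that, for every Borel $\varphi\ge0$,
\begin{equation}\label{eq:dom}
\E\big[\ind{X\in\cC}\,\varphi(\Pi_\bF X,U,Z)\big]\le K^B\,\E\big[g_\cC\,\varphi(\Pi_\bF X,U,Z)\big].
\end{equation}
It is enough to prove this for each fixed $(U,Z)$ and each bounded function $\varphi$ of $\Pi_\bF X$. Both sides are then continuous in the mean $M$, so we may assume that $U$ is rational. Let $\bF'$ be obtained by adding the columns of $U$ to the left subspace of every frame of $\bF$. Then $\Pi_{\bF'}M=M$, so the likelihood ratio of $X$ with respect to $\gamma$ is a function of $\Pi_{\bF'}X$. The blocks are independent under $\gamma$, and part 3 of Lemma \ref{lem:cells} gives $\gamma(\cC\mid\Pi_{\bF'}X)\le K^Bg_\cC$. This proves \eqref{eq:dom}.

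\subsubsection{A Forbidden Interval}

Let $\cG$ be the event that the final blackboard is large, that the conclusion of Lemma \ref{lem:tap} holds, and that
\begin{equation}\label{eq:good}
\|E\|\le2(\sqrt n+\sqrt p),\qquad\|U^TU-pI\|\le n^{2/3},\qquad\max_b\|Z_b^TZ_b-n_bI\|\le n^{2/3}.
\end{equation}
Then $\Pb(\cG)\to1$. On $\cG$, the quantities $\|X\|$, $|U|$ and $|Z|$ are at most $C\sqrt n$.

On $\cG$, let $\cL_t=\cL(\bF_\cC)$, where $\cC$ is the cell of time $t$ that contains $X$. Then $\cL_0=0$. By \eqref{eq:nuclear}, the contribution of block $b$ to \eqref{eq:loglik} is at most
\[
2s\|X\|\,|U|\,|Z_b|+\tfrac12s^2|U|^2|Z_b|^2\le Cn/\sqrt B
\]
in absolute value, whatever its frame. Only one frame changes from time $t$ to time $t+1$. We choose $B$ so large that
\begin{equation}\label{eq:nojump}
|\cL_{t+1}-\cL_t|\le\iota n\quad\text{on }\cG .
\end{equation}

\begin{proposition}\label{prop:interval}
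For every $t\le N$, the event $\cA_t=\cG\cap\{\iota n<\cL_t\le2\iota n\}$ has probability less than $1/K$.
\end{proposition}

We first deduce the theorem. By \eqref{eq:nojump} and a union bound,
\[
\Pb(\cG,\ \cL_N>\iota n)\le N/K\to0 .
\]
Each cell $\cC$ of time $N$ determines the output $\hat z_\cC$. Let $\mathcal S_\cC$ be the event that $\ell(\hat z_\cC,z^*)\le1-\max_aw_a-\xi$. It depends only on $z^*$, and Hoeffding's inequality gives $\Pb(\mathcal S_\cC)\le k!\,e^{-2\xi^2n}$. Apply \eqref{eq:dom} with $\bF=\bF_\cC$, and then change the law of $\Pi_{\bF_\cC}X$ to its law under $\gamma$. Together with \eqref{eq:mass}, this gives
\begin{align*}
\Pb\big(\cG,\ \cL_N\le\iota n,\ \ell(\hat z,z^*)\le1-\max_aw_a-\xi\big)
&\le K^Be^{\iota n}\sum_\cC\E_\gamma[g_\cC]\,\Pb(\mathcal S_\cC)\\
&\le k!\,K^{B+1}e^{(\iota-2\xi^2)n}.
\end{align*}
The right side tends to zero, since $(B+1)/J\le\iota/2$ and $\iota\le\xi^2$. This proves Theorem \ref{thm:comm}.

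It remains to prove Proposition \ref{prop:interval}. Suppose that $\Pb(\cA_t)\ge1/K$ for some $t$, and let
\[
\tP=\Pb(\,\cdot\mid\cA_t)\le K\Pb ,
\]
with expectation $\tE$. All cells below are of time $t$.

\subsubsection{Enlarging the Frames}

We define increasing systems $\bF^0\subset\dots\subset\bF^J$ and histories $\omega_0,\dots,\omega_J$. Let $\cC$ be the cell that contains $X$, and put $\bF^0=\bF_\cC$ and $\omega_0=(\cC,\Pi_{\bF^0}X)$. Given $\omega_{j-1}$, we proceed as follows.
\begin{enumerate}
\item Let $\bar U^{j-1}=\tE[U\mid\omega_{j-1}]$ and $\bar Z^{j-1}=\tE[Z\mid\omega_{j-1}]$, using fixed Borel versions.
\item For each $b$, choose rational matrices within distance $1$ of $\bar U^{j-1}$ and $\bar Z^{j-1}_b$ by a fixed rule. Add their columns to the left and right subspaces of the $b$th frame. Call the result $F_b^j=(W_b^j,V_b^j)$.
\item For each $b$, approximate $P_{W_b^j}U$ and $P_{V_b^j}Z_b$ to within $\sqrt{n/J}$. To do so, use fixed nets of the balls of radius $C\sqrt n$ in $W_b^j\otimes\R^r$ and $V_b^j\otimes\R^r$. Let $y_j$ be the list of the indices of the chosen net points.
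\item Put $\omega_j=(\omega_{j-1},\Pi_{\bF^j}X,y_j)$.
\end{enumerate}
All these frames have dimension at most $d$. The sequence $y=(y_1,\dots,y_J)$ therefore ranges over a fixed set of size at most $(C\sqrt J)^{rdBJ}$. We choose $\varepsilon$ so small that this size is at most $K$ and that $Bd\le c_1n$.

The sequences $\bar U^j$ and $\bar Z^j$ are $\tP$-martingales with norms at most $C\sqrt n$. Their increments are orthogonal. Hence there is a deterministic $j\in[J]$ with
\[
\tE\big(|\bar U^j-\bar U^{j-1}|^2+|\bar Z^j-\bar Z^{j-1}|^2\big)\le Cn/J .
\]
We fix this $j$ and write $\omega,\bF,W_b,V_b,\bar U,\bar Z$ for the objects at step $j$.

By item 2, $|P_{W_b}^\perp\bar U|\le|\bar U^j-\bar U^{j-1}|+1$. By item 3, $P_{W_b}U$ is within $\sqrt{n/J}$ of a function of $\omega$, so $|P_{W_b}(U-\bar U)|\le2\sqrt{n/J}$. The same bounds hold for $V_b$ and $Z_b$. Consequently
\begin{equation}\label{eq:Gamma}
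\Gamma:=\sum_{b=1}^B\big(|P_{W_b}U-\bar U|+|P_{V_b}Z_b-\bar Z_b|\big)\qquad\text{satisfies}\qquad\tE\,\Gamma\le CB\sqrt{n/J}.
\end{equation}
The identity $P_{W_b}U-\bar U=P_{W_b}(U-\bar U)-P_{W_b}^\perp\bar U$ is an orthogonal decomposition. So each of the four sums
\begin{equation}\label{eq:four}
\sum_b|P_{W_b}(U-\bar U)|,\quad\sum_b|P_{W_b}^\perp\bar U|,\quad\sum_b|P_{V_b}(Z_b-\bar Z_b)|,\quad\sum_b|P_{V_b}^\perp\bar Z_b|
\end{equation}
is at most $\Gamma$.

We next compare $\tP$ with the unconditioned model. For fixed $\cC$ and $y$, let $\omega^{\cC,y}(X)$ be the history obtained by running the construction with these values imposed. It is defined for every $X$, whether or not $X\in\cC$. The event that it produces a given sequence of systems is determined by $\Pi_{\bF}X$, where $\bF$ is the last system of the sequence. On that event, the history itself is a function of $\Pi_\bF X$. We may therefore apply \eqref{eq:dom} to each of the countably many sequences and add the results. For every Borel $\varphi\ge0$, this yields
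\begin{equation}\label{eq:master}
\tE\,\varphi(\omega,U,Z)\le K^{B+1}\sum_{\cC,y}\E\Big[g_\cC\,\ind{\cL(\bF_\cC)\le2\iota n}\,\varphi\big(\omega^{\cC,y}(X),U,Z\big)\Big].
\end{equation}
By \eqref{eq:mass}, we also have $\sum_{\cC,y}\E_\gamma g_\cC\le K^2$.

\subsubsection{The Posterior Mean Remains Small}

Apply \eqref{eq:master} with $\varphi=\ind{|P_{W_1}U|^2>\delta p}$, and consider the term of a fixed pair $(\cC,y)$. Given $(U,Z)$, the matrices $\Pi_{\bF_\cC}X$ and $X-\Pi_{\bF_\cC}X$ are independent. On $\{\cL(\bF_\cC)\le2\iota n\}$, the first has density at most $e^{2\iota n}$ with respect to its law under $\gamma$. So the term is at most
\[
e^{2\iota n}\int g_\cC(Y)\;\E\,\varphi\big(\omega^{\cC,y}(\Pi_{\bF_\cC}Y+X-\Pi_{\bF_\cC}X),U,Z\big)\,\gamma(dY).
\]

For fixed $Y$, the history inside the expectation can be computed by adaptive queries to $X$. One queries bases of the left and right subspaces of the successive frames, padding the right vectors with zeros outside their block. This takes at most $Bd\le c_1n$ queries, and the left queries span a space that contains $W_1$. By Lemma \ref{lem:query}, the expectation is at most $e^{-c_1n}$. Summing over $(\cC,y)$, we get
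\[
\tP\big(|P_{W_1}U|^2>\delta p\big)\le K^{B+3}e^{(2\iota-c_1)n}=o(1).
\]
Since $|\bar U|\le|P_{W_1}U|+\Gamma$, Markov's inequality and \eqref{eq:Gamma} give
\begin{equation}\label{eq:small}
\tP\big(|\bar U|^2>4\delta p\big)\le CB/\sqrt J+o(1).
\end{equation}

\subsubsection{Lower and Upper Bounds on $\tE\,\cL(\bF)$}

Define a measure on histories by
\[
\nu(\cdot)=\sum_{\cC,y}\E_\gamma\big[g_\cC\,\ind{\omega^{\cC,y}(X)\in\cdot}\big].
\]
Its total mass is at most $K^2$. Let $\pi$ be the prior law of $(U,Z)$. In \eqref{eq:master}, drop the indicator and change the law of $\Pi_\bF X$ to its law under $\gamma$, again separately for each sequence of systems. This shows that the law of $(\omega,U,Z)$ under $\tP$ has density at most $K^{B+1}e^{\cL(\bF)}$ with respect to $\nu\otimes\pi$.

Normalize $\nu$ to a probability measure $\bar\nu$. The Kullback--Leibler divergence of the law of $(\omega,U,Z)$ from $\bar\nu\otimes\pi$ is then at most $(B+3)n/J+\tE\,\cL(\bF)$. By the chain rule, it is at least $\tE\,\mathrm{KL}(\tP_{U,Z\mid\omega}\,\|\,\pi)$. We bound the latter from below by the Donsker--Varadhan formula, with test functions that are linear in $(U,Z)$. Since $\pi$ is a product measure, we obtain
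\begin{equation}\label{eq:lower}
\tE\Big[\frac12|\bar U|^2+\sum_{i=1}^n\mathcal I(\bar Z_i)\Big]\le\tE\,\cL(\bF)+\frac{(B+3)n}{J},
\end{equation}
where $\bar Z_i$ here denotes the $i$th row of $\bar Z$.

For the upper bound on $\tE\,\cL(\bF)$, write $\Pi=\Pi_\bF$. We use \eqref{eq:good}, \eqref{eq:four} and $s\|X\|\le C$ in each of the following three estimates.

\emph{The linear term.} The matrix $\Pi X$ is a function of $\omega$, while $U-\bar U$ and $Z-\bar Z$ have conditional mean zero. Hence
\[
\tE\ip{\Pi X}{M}=s\,\tE\ip{\Pi X}{\bar U\bar Z^T}+s\,\tE\big\langle X,\Pi\big((U-\bar U)(Z-\bar Z)^T\big)\big\rangle .
\]
By \eqref{eq:nuclear}, the second term is at most $C\sqrt n\,\tE\Gamma$. In the first term we replace $\Pi X$ by $X$, at a cost of at most $s\|X\|\sum_b|P_{W_b}^\perp\bar U|\,|\bar Z_b|\le C\sqrt n\,\Gamma$. Therefore
\begin{equation}\label{eq:u1}
\tE\ip{\Pi X}{M}\le s\,\tE\ip{E}{\bar U\bar Z^T}+s\,\tE\ip{M}{\bar U\bar Z^T}+C\sqrt n\,\tE\Gamma .
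\end{equation}

\emph{The signal term.} Splitting along $W_1$ gives
\[
|(U-\bar U)^T\bar U|\le|P_{W_1}(U-\bar U)|\,|\bar U|+|U-\bar U|\,|P_{W_1}^\perp\bar U|\le C\sqrt n\,\Gamma .
\]
Splitting along each $V_b$ gives $|(Z-\bar Z)^T\bar Z|\le C\sqrt n\,\Gamma$ in the same way. So
\begin{equation}\label{eq:u2}
s\ip{M}{\bar U\bar Z^T}=s^2\ip{U^T\bar U}{Z^T\bar Z}\le s^2|\bar U|^2|\bar Z|^2+C\sqrt n\,\Gamma .
\end{equation}

\emph{The quadratic term.} The smallest eigenvalue of $U^TP_{W_b}^\perp U$ is at least $p-n^{2/3}-|P_{W_b}U|^2$, and that of $Z_b^TZ_b$ is at least $n_b-n^{2/3}$. By \eqref{eq:split},
\begin{align}
|\Pi M|^2&\ge s^2\sum_b\Big(n_b|P_{W_b}U|^2+\big(p-|P_{W_b}U|^2\big)|P_{V_b}Z_b|^2\Big)-o(n)\notag\\
&\ge\rho'|\bar U|^2+\rho|\bar Z|^2-s^2|\bar U|^2|\bar Z|^2-C\sqrt n\,\Gamma-o(n).\label{eq:u3}
\end{align}

We insert \eqref{eq:u1}--\eqref{eq:u3} into \eqref{eq:loglik} and combine the result with \eqref{eq:lower} and \eqref{eq:Gamma}. The terms that remain are those of \eqref{eq:Psi}, and we find
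\begin{equation}\label{eq:Psilower}
\tE\,\Psi(\bar U,\bar Z)\ge-CBn/\sqrt J-o(n).
\end{equation}

\subsubsection{Obtaining the Contradiction}

Under $\tP$, the conclusion of Lemma \ref{lem:tap} holds almost surely, and it applies to $(\bar U,\bar Z)$ whenever $|\bar U|^2\le4\delta p$. In all cases, $\Psi(\bar U,\bar Z)+c_0(|\bar U|^2+|\bar Z|^2)\le Cn$. Together with \eqref{eq:small} and \eqref{eq:Psilower}, this gives
\[
\tE\big(|\bar U|^2+|\bar Z|^2\big)\le CBn/\sqrt J+o(n).
\]
The system $\bF_\cC$ is contained in $\bF$. By \eqref{eq:nuclear},
\[
\cL_t\le\ip{X}{\Pi_{\bF_\cC}M}\le C\sqrt n\sum_b\big(|P_{W_b}U|+|P_{V_b}Z_b|\big)\le C\sqrt n\big(B|\bar U|+B|\bar Z|+\Gamma\big).
\]
Hence $\tE\,\cL_t\le CB^{3/2}J^{-1/4}n+o(n)$. If $J$ is large enough, this is less than $\iota n$. But $\cL_t>\iota n$ almost surely under $\tP$. This contradiction proves Proposition \ref{prop:interval} and completes the proof of Theorem \ref{thm:comm}.\qed

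\subsection{Proof of Theorem \ref{thm:main}}

Take $w_a=1/k$ and $r=k-1$. Let $x_1,\dots,x_k$ be the vertices of a regular simplex with $\ip{x_a}{x_{a'}}=k\ind{a=a'}-1$. Then \eqref{eq:isotropic} holds. Since $\Delta<\Delta_*$, we can choose $\rho$ with
\[
\frac{\Delta^2}{2k}<\rho<\frac1{\sqrt\alpha},
\]
so that $\lambda<1$. In model \eqref{eq:bayes}, $|\theta_a^*-\theta_{a'}^*|^2\to2k\rho>\Delta^2$ in probability for all $a\ne a'$. It follows that the parameters lie in $\mathcal P(\Delta)$ with probability $1-o(1)$.

Let $B$ and $\varepsilon_0$ be given by Theorem \ref{thm:comm}. The $B$ players can simulate a $(T,S)$-algorithm as follows. Each runs the algorithm on their own block and then writes its state on the blackboard. In the last pass they also write the labels it emits. This takes at most $BTS+n\lceil\log_2k\rceil$ bits, which is at most $\varepsilon_0n^2$ if $TS\le\varepsilon_0n^2/(2B)$.

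By Theorem \ref{thm:comm}, the risk of the algorithm in model \eqref{eq:bayes} is at least $1-1/k-\xi-o(1)$. The supremum of its risk over $\mathcal P(\Delta)$ therefore obeys the same bound.\qed

\appendix

\section{Proofs of Key Lemmas}\label{app:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
We use versions of conditional probabilities with values in $[0,1]$. A \emph{triple of level $l$} is a triple $(A',F,\mathcal S)$ with the following properties. The frame $F$ has dimension at most $hl$, the set $\mathcal S$ is determined by $\Pi_FY$, the set $A'$ is contained in $A\cap\mathcal S$, and
\[
\gamma(A'\mid\Pi_FY)\ge K^l\gamma(A)\quad\text{almost surely on }\mathcal S .
\]
The set $A$, the zero frame and the whole space form a triple of level $0$.

Given a triple of level $l$, list the frames $F_1,F_2,\dots$ that contain $F$ and have dimension at most $\dim F+h$. Put $A_0=A'$ and define
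\[
\mathcal S_i=\big\{\gamma(A_{i-1}\mid\Pi_{F_i}Y)>K^{l+1}\gamma(A)\big\},\qquad A_i=A_{i-1}\setminus\mathcal S_i .
\]
Each $(A_{i-1}\cap\mathcal S_i,F_i,\mathcal S_i)$ is a triple of level $l+1$, and we treat it recursively. The remainder $\cC=\bigcap_iA_i$ becomes a cell, with
\[
F_\cC=F,\qquad g_\cC=K^l\gamma(A)\,\mathbb I_{\mathcal S}.
\]
Since $K^{D+1}\gamma(A)>1$, all the sets $\mathcal S_i$ are empty when $l=D$. So the recursion stops there, the cells partition $A$, and part 1 holds.

For each $i$ we have $\gamma(\cC\mid\Pi_{F_i}Y)\le\gamma(A_i\mid\Pi_{F_i}Y)\le K^{l+1}\gamma(A)$. The left side vanishes outside $\mathcal S$, because $\cC\subset\mathcal S$ and $\mathcal S$ is determined by $\Pi_{F_i}Y$. This is part 3.

Finally, $\E_\gamma g_\cC=K^l\gamma(A)\gamma(\mathcal S)\le\gamma(A')$. The sets $A'$ of any one level are disjoint subsets of $A$, and there are $D+1$ levels. This is part 2.
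\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:query}]
The idea is to guess a few rounded coefficients, after which the answers reveal no more than a weak noisy observation of $U$ and $Z$.

We fix the internal randomness of the procedure. We may orthogonalize the queries and add further ones, since this can only enlarge $W$ and $V$. So assume that there are $m=\lfloor3c_1n\rfloor$ queries, alternately left and right, and that each is a unit vector orthogonal to the earlier ones on its side. Let $W$ and $V$ denote the current spans.

Given $(U,Z)$ and the past, $P_W^\perp EP_V^\perp$ is standard Gaussian on the range of $I-\Pi_{(W,V)}$. So the part of an answer that is not already known has the form
\begin{align*}
P_W^\perp(Uy+g)\ \text{ with }y=sZ^Tv,&\qquad\text{for a right query }v,\\
P_V^\perp(Zy+g)\ \text{ with }y=sU^Tu,&\qquad\text{for a left query }u,
\end{align*}
where $g$ is a fresh standard Gaussian vector. We call $y\in\R^r$ the \emph{coefficient} of the query.

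\emph{Step 1: rounding the coefficients.} Fix $\kappa\in(0,1)$ with $(1+\kappa)^6\lambda<1$. Fix a small $\tau>0$ and put $\tau'=(1+\kappa)^3\rho\tau$. Call $(W,V)$ \emph{regular} if
\[
\|P_WU\|^2\le(1+\kappa)^2\tau p\qquad\text{and}\qquad\|P_VZ\|^2\le(1+\kappa)^2\tau'n .
\]
If $\tau$ is small, a regular pair satisfies $|P_WU|^2\le\delta p$ and $|P_VZ|^2\le\delta n$. It is therefore enough to bound, for each $j\le m$, the probability that regularity is first lost when the $j$th query vector is added.

On this event, arrange the coefficients of the first $j-1$ queries as the columns of two matrices, one for right queries and one for left queries. With $W$ and $V$ taken before the $j$th query, their squared operator norms are
\[
s^2\|P_VZ\|^2\le(1+\kappa)^2\rho'\tau'\le\frac{\tau}{1+\kappa}\qquad\text{and}\qquad s^2\|P_WU\|^2\le\frac{\tau'}{1+\kappa}.
\]
Round each coefficient to the lattice $n^{-1/2}\mathbb Z^r$. This moves each matrix by at most $\sqrt{rm/n}$. If $c_1$ is small, the rounded matrices have squared operator norms at most $\tau$ and $\tau'$. Call a sequence of lattice points with this property \emph{admissible}. By counting lattice points in a ball, the number of admissible sequences is at most $(C\sqrt{n/m})^{rm}$.

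\emph{Step 2: a fixed sequence of coefficients.} Fix $j$ and an admissible sequence. Let $\mathbb Q$ be the law of the run in which the first $j-1$ answers are generated with this sequence in place of the true coefficients. These answers can be produced from
\[
Y=\sqrt\tau\,U+G,\qquad Y'=\sqrt{\tau'}\,Z+G'
\]
and independent noise, where $G$ and $G'$ are standard Gaussian. Indeed, let $Q$ be the matrix of right coefficients, so that $\|Q\|^2\le\tau$, and let $G''$ be standard Gaussian. Then
\[
\tau^{-1/2}YQ+G''(I-Q^TQ/\tau)^{1/2}
\]
equals $UQ$ plus standard Gaussian noise independent of $U$. Left queries are handled in the same way with $Y'$. Thus, under $\mathbb Q$, the spans after the $j$th query vector is added are conditionally independent of $(U,Z)$ given $(Y,Y')$.

Let $\hat U=\E[U\mid Y]$ and $\hat Z=\E[Z\mid Y']$. The entries of $\hat U$ are i.i.d.\ $\mathcal N(0,\tau/(1+\tau))$. The rows of $\hat Z$ are i.i.d.\ and bounded. A Taylor expansion using \eqref{eq:isotropic} gives
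\[
\hat Z_i=\sqrt{\tau'}\,Y_i'+O\big(\tau'(1+|Y_i'|^2)\big),
\]
so the rows have second moment matrix $\tau'I+O(\tau'^{3/2})$. For small $\tau$ it follows that
\[
\|\hat U\|^2\le(1+\kappa)\tau p\qquad\text{and}\qquad\|\hat Z\|^2\le(1+\kappa)\tau'n
\]
outside an event of probability $e^{-cn}$. Here and below, $c>0$ may depend on $\kappa$ and $\tau$ but not on $c_1$.

Given $(Y,Y')$, the rows of $U-\hat U$ and of $Z-\hat Z$ are independent, centered and uniformly sub-Gaussian. Take $1/2$-nets of the unit spheres of $W\otimes\R^r$ and $V\otimes\R^r$. A union bound shows that
\[
|P_W(U-\hat U)|\le\tfrac\kappa3\sqrt{\tau p}\qquad\text{and}\qquad|P_V(Z-\hat Z)|\le\tfrac\kappa3\sqrt{\tau'n}
\]
outside an event of probability $5^{rm}e^{-cn}$. Since $\sqrt{1+\kappa}+\kappa/3\le1+\kappa$, the pair $(W,V)$ is irregular with $\mathbb Q$-probability at most $2\cdot5^{rm}e^{-cn}$.

\emph{Step 3: changing the measure.} Let $\mathcal M$ be the event that $\|U\|\le2\sqrt p$ and that the first $j-1$ true coefficients round to the fixed sequence. Whether a coefficient rounds correctly is decided by $(U,Z)$ and the past, before its answer is drawn. If it does, the conditional means of that answer under $\Pb$ and $\mathbb Q$ differ by at most $\max\{\|U\|,\|Z\|\}\sqrt{r/n}\le C$.

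Integrating the answers one at a time, we see that the likelihood ratio $\mathcal R=d\Pb/d\mathbb Q$ of the first $j-1$ answers satisfies $\E_{\mathbb Q}[\mathcal R^2\,\mathbb I_{\mathcal M}]\le e^{Cm}$. By the Cauchy--Schwarz inequality,
\[
\Pb(\mathcal M,\ \text{irregular after query }j)\le\big(2e^{Cm}5^{rm}e^{-cn}\big)^{1/2}.
\]
We sum over $j$ and over admissible sequences, and add $\Pb(\|U\|>2\sqrt p)\le e^{-cn}$. The total is at most $\exp\{Cc_1\log(1/c_1)n-cn/2\}$, which is at most $e^{-c_1n}$ if $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tap}]
We use the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT}: if two almost surely bounded Gaussian processes have the same means, and the increments of the second have variances at least as large as those of the first, then the expected supremum of the second is at least that of the first.

Let $\mu\in(0,1/(4R^2)]$ be a small constant to be chosen, and put $\kappa=\mu^2$.

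\emph{Step 1: a separable lower bound on $\mathcal I$.} By Hoeffding's lemma, $\mathcal I(v)\ge|v|^2/(2R^2)$ for all $v$. Taking $y=v$ in the definition of $\mathcal I$ and using \eqref{eq:isotropic}, we find $t_0>0$ such that $\mathcal I(v)\ge(1-\kappa)|v|^2/2$ for $|v|\le t_0$. Put $t_1=t_0/(R\sqrt{2r})$, and define for $t\in\R$
\[
f(t)=\max\Big\{\frac{t^2}{4R^2},\ \frac{1-\kappa}{2}\min\{t^2,t_1^2\}\Big\}.
\]
Then $\sum_{l=1}^rf(v_l)\le\mathcal I(v)$ for every $v\in\R^r$. For $|v|\le t_0$ this follows from $f(t)\le(1-\kappa)t^2/2$. For $|v|>t_0$ the sum is at most $|v|^2/(4R^2)+rt_1^2/2\le|v|^2/(2R^2)$.

If $|A|^2\le4\delta p$, the quartic term of $\Psi$ is at most $6\delta\rho|H|^2$. So $\Psi(A,H)-6\delta\rho|H|^2$ is at most the sum, over the $r$ pairs $(u,v)$ of corresponding columns of $A$ and $H$, of
\[
\psi(u,v)=s\,u^TEv-\frac{1+\rho'}2|u|^2-\frac\rho2|v|^2-\sum_{i=1}^nf(v_i).
\]

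\emph{Step 2: fixed radii.} Restrict to $|u|=r_1\le2\sqrt{\delta p}$ and to $v\in[-R,R]^n$ with $|v|=r_2$. Compare $u^TEv$ with $r_2\ip{g}{u}+r_1\ip{g'}{v}$, where $g$ and $g'$ are independent standard Gaussian vectors. Between $(u,v)$ and $(u',v')$, the variance of the increment of the second process exceeds that of the first by
\[
2\big(r_1^2-\ip{u}{u'}\big)\big(r_2^2-\ip{v}{v'}\big)\ge0 .
\]
We apply the Sudakov--Fernique inequality, use $s\,\E|g|\le\sqrt\rho$, and add and subtract $\mu|v|^2/2$. This gives
\[
\E\sup\Big\{s\,u^TEv-\sum_if(v_i)\Big\}\le\sqrt\rho\,r_1r_2-\frac\mu2r_2^2+n\,\E f^*(sr_1g_1'),
\]
where $f^*(y)=\sup_t\{yt-f(t)+\mu t^2/2\}$. Treating $|t|\le t_1$ and $|t|>t_1$ separately, we have
\[
f^*(y)\le\frac{y^2}{2(1-\kappa-\mu)}+2R^2y^2\,\ind{|y|>t_1/(8R^2)} .
\]
Now $s^2r_1^2\le4\delta\rho$. If $\delta$ is small in terms of $\mu$, the second term therefore contributes at most $\kappa s^2r_1^2/2$ to $\E f^*(sr_1g_1')$. Put $\mu'=(1-\kappa-\mu)^{-1}-1+\kappa$, so that $\mu'=\mu+O(\mu^2)$. Then
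\[
\E\sup\psi\le-\frac12\Big[(1-\rho'\mu')r_1^2-2\sqrt\rho\,r_1r_2+(\rho+\mu)r_2^2\Big].
\]
The quadratic form in brackets has determinant
\[
(1-\rho'\mu')(\rho+\mu)-\rho=\mu(1-\rho\rho')+O(\mu^2).
\]
Since $\rho\rho'\to\lambda<1$, we can fix $\mu$ so small that the form is positive definite, uniformly in large $n$. Hence there is $c_0>0$, not depending on $\delta$, such that
\[
\E\sup\psi\le-2c_0(r_1^2+r_2^2).
\]
We also require that $6\delta\rho\le c_0$.

\emph{Step 3: all radii.} For fixed radii, the supremum is a Lipschitz function of $E$ with constant $sr_1r_2\le C\sqrt n$. By Gaussian concentration, it exceeds its mean by $n^{2/3}$ with probability at most $\exp(-n^{1/3}/C)$. We take a union bound over the polynomially many radii in $n^{-1}\mathbb Z$.

A general pair $(u,v)$ can be shrunk to such radii by moving each vector by at most $1/n$. On the event $\|E\|\le C\sqrt n$, this changes $\psi$ by $O(1)$, because $f$ is Lipschitz on $[-R,R]$. So, with probability $1-o(1)$,
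\[
\psi(u,v)\le-2c_0(|u|^2+|v|^2)+2n^{2/3}
\]
for all $|u|^2\le4\delta p$ and $v\in[-R,R]^n$. Summing over the $r$ columns and adding $6\delta\rho|H|^2$ proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{prop:spectral}}\label{app:spectral}

We use the following result of \cite{BGN}. Let $E\in\R^{p\times n}$ be standard Gaussian and let $u,v$ be deterministic unit vectors. If $\sigma^2/p\to a\in(\sqrt\alpha,\infty)$, then
\[
\frac{\|\sigma uv^T+E\|^2}{p}\to\frac{(1+a)(\alpha+a)}{a}>(1+\sqrt\alpha)^2
\]
in probability. Recall also that $\|E\|^2/p\to(1+\sqrt\alpha)^2$.

In this appendix $E=(\epsilon_1,\dots,\epsilon_n)$, and $c,c'>0$ denote constants that depend only on $k$, $\alpha$ and $\Delta$. All statements are uniform over $\mathcal P(\Delta)$.

\emph{The leading singular value.} Let $P_c=\E X_c$, and let $n_a$ be the size of cluster $a$. The matrix $P_c$ has rank at most $k-1$, and
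\[
|P_c|^2=\frac1n\sum_{a<a'}n_an_{a'}|\theta_a^*-\theta_{a'}^*|^2\ge(1-o(1))\frac{(k-1)n\Delta^2}{2k}.
\]
Therefore $\liminf\|P_c\|^2/p\ge\alpha\Delta^2/(2k)>\sqrt\alpha$.

Restrict $X_c$ to the orthogonal complements of the all-ones vector and of the other singular vectors of $P_c$. This leaves a rank-one model whose dimensions are reduced by at most $k$. Along subsequences on which $\|P_c\|^2/p$ converges to a finite limit we apply the result above, and otherwise we apply Weyl's inequality. In both cases, $\|X_c\|\ge(1+c)\|E\|$ with probability $1-o(1)$.

\emph{Power iteration.} With probability $1-o(1)$, the initial vector has inner product at least $1/n$ in absolute value with a leading left singular vector of $X_c$. Given any fixed $c'>0$, a large enough $C_0$ then ensures that
\[
|X_cv|\ge|X_c^Tu|\ge(1-c')\|X_c\| .
\]
Take $c'$ small in terms of $c$. Since $|P_cv|\ge|X_cv|-\|E\|$ and $\|P_c\|\le\|X_c\|+\|E\|\le2\|X_c\|$, we get $|P_cv|\ge c\|P_c\|$ with a new constant $c$.

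\emph{Rounding.} The rows of $P_c$ are constant on clusters. So the means $m_a$ of $\sqrt n\,v$ over the clusters satisfy $\sum_a(n_a/n)m_a^2\ge c^2$. They also satisfy $\sum_an_am_a=0$, because the entries of $v$ sum to zero. Hence $\max_am_a-\min_am_a\ge c$.

Truncation at $L$ changes each mean by at most $2k/L$. For $L=8k/c$, two of the truncated means therefore differ by at least $c/2$. Match label $1$ to the cluster with the larger of these two means, and label $2$ to the other. The expected fraction of correctly labeled points is then at least
\[
\frac1k\Big(1+\frac{c}{4L}\Big)-o(1).
\]
This proves the bound on the risk.

\emph{Resources.} Each product $X_cX_c^Tu=\sum_i(X_i-\bar X)\ip{X_i-\bar X}{u}$ takes one pass, and the algorithm stores $O(n)$ numbers. With probability $1-o(1)$ all these numbers are polynomially bounded. The inner product of $u$ with the leading left singular vector does not decrease in absolute value, so each iteration magnifies rounding errors by at most a polynomial factor. Keeping $O(\log^2n)$ binary digits per number therefore changes $v$ by at most $n^{-10}$, which does not affect the conclusion.\qed

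\end{document}
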